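# Algebraic groups over local function fields are of type I

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of rational points of any algebraic group over a local field of positive characteristic is of type I. This settles the case left open by Bekka and Echterhoff. For unipotent groups we prove that all irreducible unitary and all irreducible smooth representations are admissible, which answers questions of Boyarchenko and Carter.

## Introduction

A second countable locally compact group is *of type I* if each of its factor representations is a multiple of an irreducible one. A representation of a totally disconnected group is *admissible* if the fixed space of each compact open subgroup is finite-dimensional. Such a group is *CCR* if all its irreducible unitary representations are admissible.

**Known results.** Bekka and Echterhoff [BE], extending work of Dixmier, Harish-Chandra and Bernstein, proved that linear algebraic groups over local fields of characteristic 0 are of type I. In characteristic $p>0$ the type I property was known for:

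- reductive groups (Bernstein [Be]) and connected quasi-reductive groups (Solleveld [So]);
- groups $\exp\mathfrak n$ with $\mathfrak n$ a nilpotent Lie algebra of class $<p$ (Howe [Ho], Echterhoff–Klüver [EK]);
- algebra groups $1+J$ (Boyarchenko [Bo]; see [AD] for smooth representations of their involutive analogues);
- several classes of two-step nilpotent groups (Caprace–Carter [CC]).

The general case is left open in the introduction of [BE]. Even the unipotent case is recorded as open in [Bo, after Proposition 5.4], [Ca, Problem 5.14] and [CC].

**New results.** Let $k=\mathbb F_q((t))$ have characteristic $p$, where $p=2$ is allowed. Put $k_n=k^{p^n}$.

**Theorem A.** *For every group scheme $\mathbf G$ of finite type over $k$, the group $\mathbf G(k)$ is of type I. If $\mathbf G$ is affine, every irreducible unitary representation of $\mathbf G(k)$ is induced from an admissible irreducible representation of $\mathbf H(k_n)$, for some $n$ and some closed $k_n$-subgroup $\mathbf H$ of the Weil restriction $\operatorname{Res}_{k/k_n}\mathbf G$.*

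Together with [BE], this shows that linear algebraic groups over all local fields are of type I.

**Theorem B.** *If $\mathbf G$ is unipotent, then $\mathbf G(k)$ is CCR, and every irreducible smooth complex representation of $\mathbf G(k)$ is admissible and unitarizable.*

**Method.** We take the orbit method that Echterhoff, Li and Nest [ELN] use for the Baum–Connes conjecture: prove that the orbits on the dual of a unipotent normal subgroup are locally closed, apply Glimm's theorem, and pass to stabilizers. Their application to algebraic groups needs Kirillov theory and a Levi decomposition, and neither exists in general.

We apply the method to one-dimensional characters only, and iterate it. The difficulty is that stabilizers need not be algebraic. For example, let $s\in k$ act on $k^2$ by $(x,y)\mapsto(x,y+sx^p)$. The stabilizer of a nontrivial character of $y$ is a $k^p$-hyperplane in $k$.

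We show that stabilizers are always algebraic over some $k_n$ (§§1–3) and that the iteration terminates (§4). The terminal case is treated by a growth argument, which produces a polynomial identity in Hecke algebras (§§5–6).

### Results used

Here $F$ is a local field of characteristic $p$.

**(F1)** A smooth connected unipotent $F$-group $\mathbf H$ has a split normal subgroup $\mathbf H_s$ such that $\mathbf H/\mathbf H_s$ is *wound*, that is, receives no nonconstant $F$-morphism from $\mathbb A^1$. A split commutative unipotent group killed by $p$ is a vector group [CGP, Appendix B]. Wound groups have compact groups of $F$-points [Oe, VI.1]. The quotient map of an affine group by a split unipotent normal subgroup has a section as a map of schemes.

**(F2)** Let $\mathbb G_m$ act on a smooth connected affine $F$-group $\mathbf H$, with contracted, fixed and expanded subgroups $\mathbf H^+,\mathbf H^0,\mathbf H^-$. Multiplication $\mathbf H^+\times\mathbf H^0\times\mathbf H^-\to\mathbf H$ is an open immersion. It is an isomorphism if $\mathbf H$ is solvable [CGP, 2.1.8, 2.1.12].

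**(F3)** Let $\mathbf Q$ be a smooth connected affine $F$-group that is *quasi-reductive*, meaning that it has no nontrivial split unipotent normal subgroup. Let $\mathbf S$ be a maximal split torus. Then $\mathbf Q(F)=C\,\mathbf S(F)\,C$ for a compact set $C$. This is the Cartan decomposition [So, Theorem 5], combined with the compactness of $Z_{\mathbf Q}(\mathbf S)(F)/\mathbf S(F)$ (see [So]).

**(F4)** Write $X(A)$ for the locally compact group of continuous homomorphisms $A\to\mathbb T$. Let $A$ be closed and normal in a second countable locally compact group $G$, with all $G$-orbits in $X(A)$ locally closed. Let $\pi$ be a factor representation with $\pi(A)$ commutative. Then the spectral measure of $\pi|_A$ is concentrated on one orbit $G\chi$, and $\pi\cong\operatorname{Ind}_{G_\chi}^G\pi'$ with $\pi'|_A=\chi\cdot1$. The commutants of $\pi$ and $\pi'$ are isomorphic. This follows from [Gl, Theorem 1] and [Ma, Theorem 8.1], applied to $G/\overline{[A,A]}$.

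## 1. Sets that are algebraic over some $k_n$

Let $E$ be a finite-dimensional $k$-vector space. A subset is **$n$-closed** if it is Zariski closed in $E$ viewed as a $k_n$-vector space. It is **λ-closed** if it is $n$-closed for some $n$.

An $n$-closed set is $(n+1)$-closed. For fixed $n$, the $n$-closed sets are stable under arbitrary intersections and under preimages by $k$-polynomial maps.

Call $f:E\to k$ a **λ-function** if, for some $j$ and $n$, the function $f^{p^j}$ is a polynomial with coefficients in $k$ in $k_n$-linear forms $E\to k_n$. The name comes from the model theory of imperfect fields. The basic examples are the functions $\lambda_i$ defined by $y=\sum_{i<p}\lambda_i(y)^pt^i$.

The λ-functions are continuous and form a $k$-algebra. The λ-closed sets are exactly the common zero sets of finitely many λ-functions.

If $l:k\to k_n$ is $k_n$-linear, then $l(y)^{p^j}=l'(y^{p^j})$ for some $k_{n+j}$-linear $l':k\to k_{n+j}$. So $l\circ f$ is a λ-function whenever $f$ is. It follows that **λ-maps**, the maps whose coordinates are λ-functions, are closed under composition. In particular, their preimages of λ-closed sets are λ-closed.

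The next lemma is a form of the constructibility theorem of Bernstein and Zelevinsky [BZ, Appendix]. We include a proof. Topological terms refer to the locally compact topology.

**Lemma 1.1.** *If $X\subset k^s$ is λ-closed and $\phi:k^s\to k^m$ is linear, then $\phi(X)$ contains a dense open subset of its closure.*

*Proof.* Replacing $k$ by some $k_n$, assume that $X$ is Zariski closed. By Noetherian induction, $X$ is a finite union of sets $\mathbf X(k)$ with $\mathbf X$ smooth, affine and geometrically connected.

A finite union of locally closed sets contains a dense open subset of its closure. So it suffices to find a locally closed dense subset of $\phi(X)$ when $X=\mathbf X(k)$. After adding coordinates, $\mathbf X$ is closed in affine space.

All $\operatorname{Res}_{k/k_n}\mathbf X$ are smooth and geometrically connected [CGP, A.5.9]. Hence a λ-function that is not identically zero on $X$ is nonzero on a dense open subset of $X$. The restrictions of λ-functions to $X$ therefore form a domain. Let $L$ be its fraction field, and let $L_0$ be the subfield generated by the $f\circ\phi$ with $f$ a λ-function on $k^m$.

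The functions $\lambda_i$ show that $L_0=L_0^p(t)$. Evaluation at a point shows that $t\notin L^p$. By MacLane's criterion, $L/L_0$ is separable.

Let $x$ be the tuple of coordinate functions on $X$. Choose λ-functions $f=(f_1,\dots,f_r)$ on $k^m$, including the coordinates, such that the ideal of relations of $x$ over $L_0$ has generators with coefficients in $B=k[f\circ\phi]$. Then
$$\operatorname{Frac}(B)[x]\otimes_{\operatorname{Frac}B}L_0=L_0[x].$$
So the generic fibre of $\operatorname{Spec}B[x]\to\operatorname{Spec}B$ is geometrically reduced, and this morphism is smooth on $\{h\ne0\}$ for some nonzero $h\in B[x]$.

The $k$-points with $h\neq0$ have open image $O$ in the closed set $(\operatorname{Spec}B)(k)\subset k^r$. Thus $f^{-1}(O)$ is locally closed. It lies in $\phi(X)$, because a $k$-point of $\operatorname{Spec}B[x]$ over $f(y)$ gives a point of $X$ over $y$. It contains $\phi(X\cap\{h\ne0\})$, which is dense in $\phi(X)$. ∎

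A **λ-group** is a subgroup $G\subset\mathrm{SL}_d(k)$ that is λ-closed in $M_d(k)$. If $G$ is $n$-closed, its Zariski closure $\mathbf G$ in $\operatorname{Res}_{k/k_n}\mathrm{SL}_d$ is a smooth $k_n$-group with $\mathbf G(k_n)=G$. The rational points of any affine algebraic $k$-group form a λ-group.

A subgroup of $\mathrm{SL}_d(k)$ is **unipotent** if its elements have $p$-power order. By Kolchin's theorem it is then conjugate to a group of upper unitriangular matrices.

## 2. Curves in unipotent groups

A **curve in** a subgroup $B\subset \mathrm{SL}_d(k)$ is a matrix $P\in M_d(k[x])$ with $P(0)=1$ and $P(k)\subset B$. The curves in $B$ form a group. A group is *generated by* a family of curves if it is generated by their values.

The next lemma is the source of all algebraicity below. It assumes nothing about $B$ beyond unipotence.

**Lemma 2.1.** *Let $B$ be any unipotent subgroup of $\mathrm{SL}_d(k)$. For each $D$, the set of curves in $B$ of degree at most $D$ is λ-closed.*

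*Proof.* We first show that for $s$ prime to $p$ there is an identity
$$x=\sum_\nu f_\nu(x)^s,\qquad f_\nu\in k[x].\tag{2.1}$$
The sums of $s$-th powers form a subring of $k[x]$. It contains $1+t\mathbb F_q[[t]]$ and $t^{-s}$, hence all of $k$. It is therefore a $k$-subspace. It contains $(x+c)^s$ for all $c\in k$, and so it contains the coefficient $sx$ of $c^{s-1}$. This gives (2.1).

Assume $B$ is upper unitriangular. Let $E$ be the group of upper unitriangular $P\in M_d(k[x])$ with $P(0)=1$ and $\deg P_{ab}\le(b-a)D$ for $a<b$. It is a finite-dimensional affine space with polynomial group operations.

For $w\geq1$ put $E_w=\{P\in E:P\equiv1\bmod x^w\}$, and let $M_w\subset E_w$ be the subgroup of curves in $B$. We prove that $M_w$ is λ-closed by descending induction. For large $w$ it is trivial, and the case $w=1$ gives the lemma.

The coefficient of $x^w$ is a homomorphism $c_w:E_w\to(M_d(k),+)$ with kernel $E_{w+1}$. Write $w=p^js$ with $p\nmid s$. For $P\in M_w$ and $y\in k$ put
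$$P^{[y]}(x)=\prod_\nu P\big(f_\nu(y)x\big).$$
This lies in $M_w$ and depends polynomially on $y$. By (2.1),
$$c_w(P^{[y]})=\sum_\nu f_\nu(y)^w\,c_w(P)=y^{p^j}c_w(P).$$
Thus $c_w(M_w)$ is a $k_j$-subspace of $M_d(k)$.

Choose $P_1,\dots,P_r\in M_w$ whose images form a $k_j$-basis of it. Extend the dual basis to $k_j$-linear forms $l_i:M_d(k)\to k_j$. Then
$$\sigma(P)=\prod_iP_i^{[\,l_i(c_w(P))^{1/p^j}\,]}$$
is a λ-map from $E_w$ into $M_w$, and $c_w(\sigma(P))=c_w(P)$ for $P\in M_w$. Hence
$$M_w=\{P\in E_w:\sigma(P)^{-1}P\in M_{w+1}\},$$
which is λ-closed. ∎

For a unipotent λ-group $H$, let $H^\sharp$ be the subgroup generated by all curves in $H$. Call $H$ **split** if $H=H^\sharp$.

**Lemma 2.2.** *Let $H$ be unipotent and $n$-closed, with Zariski closure $\mathbf H$ over $k_n$. Let $\mathbf H_s$ be the split part of the identity component $\mathbf H^\circ$. Then $H^\sharp=\mathbf H_s(k_n)$. In particular, $H^\sharp$ is $n$-closed and split, and $H/H^\sharp$ is compact. There are finitely many curves $P_i$ with $H^\sharp=P_1(k)\cdots P_m(k)$.*

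*Proof.* A curve in $H$ defines a $k_n$-morphism from the affine space $\operatorname{Res}_{k/k_n}\mathbb A^1$ to $\mathbf H^\circ$. It becomes constant in the wound quotient, so $H^\sharp\subset\mathbf H_s(k_n)$.

Conversely, take a composition series of $\mathbf H_s$ with quotients $\mathbb G_a$. Lift these quotients to $k_n$-morphisms $\tilde P_i:\mathbb A^1\to\mathbf H_s$ with $\tilde P_i(0)=1$. Then $P_i(x)=\tilde P_i(x^{p^n})$ is a curve in $H$, and $\mathbf H_s(k_n)=P_1(k)\cdots P_m(k)$. Compactness follows from (F1). ∎

We call these $P_i$ *coordinate curves*. Every element of $H^\sharp$ lies on a curve $x\mapsto\prod_i P_i(x_ix)$, whose degree is bounded independently of the element.

## 3. Orbits of characters

If $G$ normalizes $A$, it acts on $X(A)$ by $(g\chi)(a)=\chi(g^{-1}ag)$.

**Proposition 3.1.** *Let $G,A\subset\mathrm{SL}_d(k)$ be λ-groups, with $A$ split unipotent and normalized by $G$. Let $\chi\in X(A)$.*

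1. *The stabilizer $G_\chi$ is a λ-group.*
2. *The map $G/G_\chi\to G\chi$ is a homeomorphism. In particular $G\chi$ is locally closed.*
3. *If $G$ is unipotent, then $G\chi$ is closed.*

*Proof.* Choose a $G$-stable flag $(F_i)$ in $k^d$ on whose quotients $A$ acts trivially. If $G$ is unipotent, require that $G$ act trivially on them too. The iterated fixed spaces of $A$, respectively $GA$, give such a flag. Put
$$W_j=\{w:(w-1)F_i\subset F_{i-j}\text{ for all }i\},\qquad A_j=(A\cap W_j)^\sharp .$$
These groups are normalized by $G$, and $A_1=A$, $A_d=1$.

Let $P$ be a curve in $A\cap W_j$. Then $P^p$ is a curve in $A\cap W_{j+1}$, and so is $[a,P]$ for $a\in A$. Hence $A_j/A_{j+1}$ is abelian and killed by $p$. If $G$ is unipotent, the same argument shows that $G$ acts trivially on $A_j/A_{j+1}$.

We prove the proposition for $A_j$ by descending induction on $j$. Let $\chi\in X(A_j)$, let $\chi'=\chi|_{A_{j+1}}$, and let $G'=G_{\chi'}$. By induction $G'$ is a λ-group.

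By (F1) and Lemma 2.2, for large $n$ there is a homomorphism $\phi:A_j\to k_n^m$, algebraic over $k_n$, that identifies $A_j/A_{j+1}$ with $k_n^m$. Fix a nontrivial character $\psi$ of $k_n$. The extensions of $\chi'$ to $A_j$ are parametrized homeomorphically by
$$\chi_b(a)=\chi(a)\,\psi(\langle b,\phi(a)\rangle),\qquad b\in k_n^m .$$

Regard
$$B=\{(a,z)\in A_j\times k_n:\chi(a)\psi(z)=1\}$$
as a unipotent subgroup of $\mathrm{SL}_{d+2}(k)$. Let $P_i$ be coordinate curves of $A_j$ for this $n$, so that $\phi(P_i(x))$ is polynomial in $x$. These curves generate $A_j$. Hence $g\chi=\chi_b$ if and only if, for every $i$,
$$x\longmapsto\Big(g^{-1}P_i(x)\,g\,P_i(x)^{-1},\ -\langle b,\phi(P_i(x))\rangle\Big)$$
is a curve in $B$.

These polynomials have bounded degree, and their coefficients are polynomial in $(g,b)$. By Lemma 2.1, the set
$$\Gamma=\{(g,b)\in G'\times k_n^m:g\chi=\chi_b\}$$
is λ-closed. Its slice $b=0$ is $G_\chi$, which proves (1).

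The projection of $\Gamma$ to $k_n^m$ is the orbit $G'\chi$. By Lemma 1.1 and homogeneity, this orbit is open in its closure. By Baire's theorem, $G'/G_\chi\to G'\chi$ is a homeomorphism.

Now suppose $g_\nu\chi\to\chi$ with $g_\nu\in G$. Then $g_\nu\chi'\to\chi'$, so by induction $g_\nu=c_\nu h_\nu$ with $c_\nu\to1$ and $h_\nu\in G'$. It follows that $h_\nu\chi\to\chi$, hence $h_\nu G_\chi\to G_\chi$, hence $g_\nu G_\chi\to G_\chi$. This proves (2).

Let $G$ be unipotent. Then $\Gamma$ is the graph of a homomorphism $G'\to k_n^m$. Its image is a locally closed subgroup, so $G'\chi$ is closed. If $g_\nu\chi\to\eta$, then by induction $g_\nu=c_\nu h_\nu$ with $c_\nu\to c\in G$ and $h_\nu\in G'$. So $c^{-1}\eta=\lim h_\nu\chi\in G'\chi$. This proves (3). ∎

Let $G$ be a λ-group, $\pi$ a factor representation of $G$, and $A$ a normal split unipotent λ-subgroup with $\pi(A)$ commutative. Proposition 3.1 and (F4) give
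$$\pi\cong\operatorname{Ind}_{G'}^G\pi',$$
where $G'=G_\chi$ is a λ-group and $\pi'$ is a factor representation that is scalar on $A$. We call $(G,\pi)\rightsquigarrow(G',\pi')$ a **Mackey step along $A$**. The representation $\pi'$ is of type I, or irreducible, exactly when $\pi$ is.

## 4. The iteration terminates

The λ-groups satisfy no descending chain condition, as $k\supset k_1\supset k_2\supset\cdots$ shows. So we cannot induct on dimension.

For a λ-group $G\subset\mathrm{SL}_d(k)$, let $W(G)$ be the kernel of its action on the composition factors of $k^d$. This is the largest normal unipotent subgroup of $G$. Put $U=U(G)=W(G)^\sharp$. For a representation $\pi$ and a subgroup $\Delta\subset U$ put
$$C_\pi(\Delta)=\{u\in U:\pi(u)\text{ commutes with }\pi(\Delta)\}.$$

**Lemma 4.1.** *If $\Delta$ is generated by a family of curves of bounded degree, then $C_\pi(\Delta)$ is a λ-group.*

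*Proof.* An element $u\in U$ lies in $C_\pi(\Delta)$ exactly when $uPu^{-1}P^{-1}$ is a curve in $U\cap\ker\pi$ for every $P$ in the family. These polynomials have bounded degree and depend polynomially on $u$. By Lemma 2.1 each condition is $n$-closed, with $n$ independent of $P$. ∎

Call $(G,\pi)$ **reduced** if $N=C_\pi(U)^\sharp$ contains $[U,U]$ and acts by scalars.

**Proposition 4.2.** *Every pair consisting of a λ-group and a factor representation becomes reduced after finitely many suitable Mackey steps.*

*Proof.* Let $l$ be the length of the $kG$-module $k^d$. Let $\gamma_1=U\supset\gamma_2\supset\cdots$ be the lower central series of the abstract group $U$. Let $c\ge1$ be minimal such that $\gamma_{c+1}$ acts by scalars. We induct on $(d-l,c)$ in lexicographic order.

If a Mackey step increases $l$, we are done by induction. Otherwise a composition series for $G$ remains one for $G'$. Then $W(G')=G'\cap W(G)$, and so $U(G')\subset U$. We assume this below.

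*Case $c\ge2$.* We have $[\gamma_c,\gamma_c]\subset\gamma_{c+2}\subset\ker\pi$. The group $\gamma_c$ is generated by the curves $[u_1,[u_2,\dots,[u_{c-1},P(x)]\dots]]$, where $u_i\in U$ and $P$ runs through a family of curves of bounded degree covering $U$. By Lemmas 4.1 and 2.2,
$$Z_1=C_\pi(\gamma_c)^\sharp\qquad\text{and}\qquad A=\big(Z_1\cap C_\pi(Z_1)\big)^\sharp$$
are split λ-groups. They are normal in $G$ and contain $\gamma_c$, and $\pi(A)$ is commutative. After a Mackey step along $A$, the group $\gamma_c(U(G'))\subset A$ acts by scalars. So $c$ decreases.

*Case $c=1$.* The group $[U,U]$ acts by a character $\theta$ and is generated by curves, so it lies in $N$. The group $\pi(N)$ is commutative. Take a Mackey step along $N$, with character $\chi$.

Then $\chi$ extends $\theta$, and $\theta$ is trivial on $[U,N]$. Hence $U$ fixes $\chi$, and $U(G')=U$. Both $\pi$ and $\pi'$ equal $\theta$ on $[U,U]$, so $C_{\pi'}(U)=C_\pi(U)$. Thus $(G',\pi')$ is reduced. ∎

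## 5. An admissibility criterion

Bernstein [Be] used commutative subalgebras of Hecke algebras to bound the dimensions of modules already known to be finite-dimensional. We use them to prove finite-dimensionality. Deducing type I properties from polynomial identities goes back to Kaplansky and Godement; see [HM] for a recent application to groups acting on trees.

**Theorem 5.1.** *Let $\pi$ be a factor representation of a totally disconnected locally compact group $G$. Suppose we are given:*

- *a neighbourhood basis $K_1\supset K_2\supset\cdots$ of compact open subgroups, with $e_r$ the projection onto the $K_r$-fixed vectors;*
- *a subadditive function $\ell:G\to[0,\infty)$ vanishing on $K_1$;*
- *finitely many finitely generated commutative submonoids $\Lambda_\sigma\subset G$, with word lengths $|\cdot|$.*

*Assume the following for every $r$.*

**(i)** *$e_r\pi(a)e_r\pi(b)e_r=e_r\pi(ab)e_r$ whenever $a,b$ lie in the same $\Lambda_\sigma$.*

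**(ii)** *There are a compact set $C_r$ and a constant $c_r$ such that each $e_r\pi(g)e_r$ is a scalar multiple of some $e_r\pi(xay)e_r$, with $x,y\in C_r$, $a\in\Lambda_\sigma$ for some $\sigma$, and $|a|\le c_r(\ell(g)+1)$.*

*Then every $e_r\pi(G)''e_r$ is finite-dimensional. In particular $\pi$ is of type I, and it is admissible if it is irreducible.*

We recall some facts on Hilbert polynomials. Let $R=\mathbb C[z_1,\dots,z_s]$, filtered by degree. For an arbitrary $R$-module $Y$, let $\operatorname{Dim}Y$ be the largest Krull dimension of a finitely generated submodule. For an integer $\delta\ge0$ put
$$m_\delta(Y)=\sup_E\ \lim_{n\to\infty}\ \delta!\,n^{-\delta}\dim_{\mathbb C}(R_{\le n}E)\ \in\ \mathbb Z_{\ge0}\cup\{\infty\},$$
where $E$ runs through the finite-dimensional subspaces of $Y$. Then:

- $m_\delta$ is additive on short exact sequences;
- $m_\delta(Y)=0$ exactly when $\operatorname{Dim}Y<\delta$;
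- $m_\delta(Y)<\infty$ implies $\operatorname{Dim}Y\le\delta$, and the converse holds for finitely generated $Y$.

*Proof of Theorem 5.1.* Discarding initial terms, assume $e_1\ne0$. Let $\mathcal H=\pi(C_c^\infty(G))$ and $H_r=e_r\mathcal He_r$. Let $\mathcal S$ be the space of smooth vectors.

Every nonzero $\mathcal H$-submodule $M\subset\mathcal S$ is faithful, because the projection onto its closure is a nonzero projection in the commutant of a factor. In particular $e_rM\ne0$.

Choose generators $a_{\sigma,1},\dots,a_{\sigma,s}$ of each $\Lambda_\sigma$, allowing repetitions. By (i), $z_i\mapsto e_r\pi(a_{\sigma,i})e_r$ defines a homomorphism $\rho_{r,\sigma}:R\to H_r$. For an $\mathcal H$-module $M$ put
$$F_r(M)=\bigoplus_\sigma e_rM,$$
with $R$ acting on the summand $\sigma$ through $\rho_{r,\sigma}$. The functor $F_r$ is exact.

**Step 1: comparison of consecutive levels.** Let $H_r(n)$ be the span of the $e_r\pi(g)e_r$ with $\ell(g)\le n$. These subspaces exhaust $H_r$, and $H_r(n)H_r(n')\subset H_r(n+n')$.

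Pass to a subsequence of $(K_r)$ such that $xK_{r+1}x^{-1}$ and $x^{-1}K_{r+1}x$ lie in $K_r$ for all $x\in C_r$. For $x,y\in C_r$, the operators $e_r\pi(x)=e_r\pi(x)e_{r+1}$ and $\pi(y)e_r=e_{r+1}\pi(y)e_r$ take finitely many values. So (ii) gives
$$H_r(n)\subset\sum_{i=1}^I x_i\,\rho_{r+1,\sigma_i}\big(R_{\le c_r(n+1)}\big)\,y_i,\tag{5.1}$$
with $x_i\in e_r\mathcal He_{r+1}$ and $y_i\in e_{r+1}\mathcal He_r$ independent of $n$.

Let $v=e_rv$ be a vector in any $\mathcal H$-module. A finite-dimensional subspace $E\subset e_r\mathcal Hv=H_rv$ lies in some $H_r(n_0)v$. Thus $\rho_{r,\sigma}(R_{\le n})E\subset H_r(n_0+bn)v$, where $b=1+\max\ell(a_{\sigma,i})$. Combining this with (5.1) gives
$$m_\delta\big(F_r(\mathcal Hv)\big)\le\kappa\sum_{i=1}^Im_\delta(R\cdot y_iv).\tag{5.2}$$
Here $y_iv$ is placed in the summand $\sigma_i$ of $F_{r+1}(\mathcal Hv)$. The constants $\kappa$ and $I$ depend on $r$ and $\delta$, but not on the module or on $v$.

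In particular,
$$\operatorname{Dim}F_{r+1}(\mathcal Hv)\le\delta\quad\Longrightarrow\quad m_\delta(F_r(\mathcal Hv))<\infty.\tag{5.3}$$
Hence $\operatorname{Dim}F_r(M)\le\operatorname{Dim}F_{r+1}(M)$ for every $M$.

**Step 2: a module of minimal dimension.** Put
$$\delta_r=\min\{\operatorname{Dim}F_r(M):0\ne M\subset\mathcal S\}\in\{0,\dots,s\}.$$
This sequence is nondecreasing, so it is eventually equal to a constant $\delta$. Fix $r$ with $\delta_r=\delta$. It suffices to prove the theorem for all such $r$. By the definition of $\delta_r$,
$$m_\delta(F_r(M'))\ge1\quad\text{for every nonzero submodule }M'\subset\mathcal S.\tag{5.4}$$

Choose a nonzero $M\subset\mathcal S$ with $\operatorname{Dim}F_{r+2}(M)=\delta$. Shrinking $M$, assume $M=\mathcal Hv$ with $v=e_rv$. By (5.3) at level $r+1$, the module $T=F_{r+1}(M)$ has $m_\delta(T)<\infty$.

Choose a finitely generated $T'\subset T$ with $m_\delta(T')=m_\delta(T)$, and let $\mathfrak a=\operatorname{Ann}_RT'$. Then $m_\delta(R/\mathfrak a)<\infty$. The module $\mathfrak aT$ is a finite sum of homomorphic images of $T/T'$, so $m_\delta(\mathfrak aT)=0$. Therefore
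$$m_\delta(Ry)\le m_\delta(R/\mathfrak a)\quad\text{for all }j\ge1\text{ and all }y\in T^{\oplus j}.$$
By (5.2), the integers $m_\delta(F_r(\mathcal Hw))$, for $w\in(e_rM)^{\oplus j}$, are bounded independently of $j$ and $w$.

**Step 3: the algebra has finite multiplicity.** Choose $j$ and $w$ maximizing this integer. For $w'\in e_rM$, the kernel of the projection $\mathcal H(w,w')\to\mathcal Hw$ is a submodule of $M$. By maximality, additivity and (5.4), it is zero.

So an element of $\mathcal He_r$ that kills $w$ kills $e_rM$, hence $M$, and is zero. Thus $\mathcal He_r\cong\mathcal Hw$, and the module
$$Y=F_r(\mathcal He_r)=\bigoplus_\sigma H_r$$
satisfies $m_\delta(Y)<\infty$.

**Step 4: a polynomial identity.** Choose a finitely generated $Y'\subset Y$ with $\operatorname{Dim}(Y/Y')<\delta$. For primes $\mathfrak p$ with $\dim R/\mathfrak p=\delta$ we have $Y_{\mathfrak p}=Y'_{\mathfrak p}$. Only finitely many of these modules are nonzero.

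The algebra $H_r$ acts $R$-linearly on $Y$ by right multiplication. If $0\ne x\in H_r$, choose $v'\in M$ with $xv'\ne0$. Then $Yx=F_r(\mathcal Hx)$ surjects onto $F_r(\mathcal Hxv')$. So $m_\delta(Yx)>0$ by (5.4), and $(Yx)_{\mathfrak p}\ne0$ for one of our primes. We obtain an embedding
$$H_r^{\mathrm{op}}\hookrightarrow\prod_{\mathfrak p}\operatorname{End}_{R_{\mathfrak p}}(Y'_{\mathfrak p}).$$

The endomorphism ring of a finitely generated module over a commutative ring is a quotient of a subring of a matrix ring over that ring. By the Amitsur–Levitzki theorem, $H_r$ satisfies a standard polynomial identity.

This identity is multilinear, so it passes to the weak closure $e_r\pi(G)''e_r$, which is a factor. An infinite-dimensional factor contains matrix algebras of every size, possibly with different units, and so satisfies no such identity. ∎

## 6. Reduced pairs

**Proposition 6.1.** *If $\pi$ is a factor representation of a λ-group $G$ and $(G,\pi)$ is reduced, then Theorem 5.1 applies to $\pi$.*

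*Proof.* Put $U=U(G)$, $Z=C_\pi(U)$ and $N=Z^\sharp$. Let $\chi$ be the character by which $N$ acts. Then $\omega(u,v)=\chi([u,v])$ is a continuous, $G$-invariant, alternating bicharacter of $U$ with radical $Z$.

**Step 1: orthogonals of open subgroups.** We claim that for every open subgroup $J\subset U$, the group $J^\perp=\{u:\omega(u,J)=1\}$ is compact modulo $N$.

Consider
$$A=\{(a,b)\in U\times U:a^{-1}b\in N\}\subset\mathrm{SL}_{2d}(k).$$
This unipotent λ-group is generated by the diagonal copy of $U$ and by $1\times N$, so it is split. It has the character $\xi(a,b)=\chi(a^{-1}b)$. The group $1\times U$ normalizes $A$, and
$$(u\xi)(a,b)=\xi(a,b)\,\omega(b,u).$$

By Proposition 3.1, $u\mapsto u\xi$ is a closed embedding $U/Z\to X(A)$. The characters that agree with $\xi$ on the open subgroup $A\cap(U\times J)$ form a compact set, whose preimage is $J^\perp/Z$. Finally $Z/N$ is compact by Lemma 2.2. This proves the claim.

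**Step 2: Cartan decomposition.** Let $G$ be $n$-closed. Put $F=k_n$ and $\varpi=t^{p^n}$, and let $\mathbf G,\mathbf U$ be the Zariski closures of $G,U$ over $F$.

The $F$-points of the largest split unipotent normal subgroup of $\mathbf G^\circ$ form a normal unipotent subgroup of $G$ generated by curves. So that subgroup is $\mathbf U$, and $\mathbf Q=\mathbf G^\circ/\mathbf U$ is quasi-reductive.

Lift a maximal split torus of $\mathbf Q$ to a split torus $\mathbf S\subset\mathbf G^\circ$ by taking a maximal torus of its preimage. Put $\Lambda=\{\mu(\varpi):\mu\in X_*(\mathbf S)\}$, which is cocompact in $\mathbf S(F)$. The map $\mathbf G^\circ(F)\to\mathbf Q(F)$ has a continuous section, and $\mathbf G^\circ(F)$ has finite index in $G$. So (F3) gives
$$G=C\,U\Lambda\,C\quad\text{with $C$ compact.}\tag{6.1}$$

**Step 3: condition (i).** The inclusion of $\mathbf S$ corresponds to a homomorphism $\mathbf S_k\to\mathrm{SL}_d$. After a change of basis it is diagonal, with weights $\alpha_1,\dots,\alpha_d$. These weights sum to zero and span $X^*(\mathbf S)\otimes\mathbb Q$.

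The nonzero differences $\alpha_i-\alpha_j$ cut $X_*(\mathbf S)\otimes\mathbb R$ into finitely many open chambers $\sigma$, whose closures are pointed rational cones. (If $\mathbf S$ is trivial there is one chamber.) By Gordan's lemma the monoids $\Lambda_\sigma=\{\mu(\varpi):\mu\in\bar\sigma\cap X_*(\mathbf S)\}$ are finitely generated. They cover $\Lambda$.

Fix $\sigma$. For a subgroup $H\subset G$, let $H^\pm$ consist of the $h\in H$ such that $h-1$ is supported on the entries $(i,j)$ with $\pm(\alpha_i-\alpha_j)>0$ on $\sigma$. Let $H^0$ consist of the elements supported on the entries with $\alpha_i=\alpha_j$. By (F2), $G^+G^0G^-$ is a neighbourhood of $1$ in $G$, and $U=U^+U^0U^-$.

Let $K_r=G\cap(1+t^rM_d(\mathbb F_q[[t]]))$ and $J_r=U\cap K_r$. The block Gauss factorization of a matrix is unique, and its factors are congruent to $1$ modulo $t^r$ if the matrix is. So for all large $r$, which are the only ones we use,
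$$K_r=K_r^+K_r^0K_r^-,\qquad J_r=J_r^+J_r^0J_r^-.$$

Each $a\in\Lambda_\sigma$ centralizes $K_r^0$ and satisfies $aK_r^+a^{-1}\subset K_r^+$ and $a^{-1}K_r^-a\subset K_r^-$. The same holds for $J_r$. Hence $aK_rb\subset K_rabK_r$ for $a,b\in\Lambda_\sigma$. Averaging over $K_r$ gives (i).

**Step 4: the length function.** Let $V$ be the direct sum of the quotients of a composition series of $k^d$, normed by the lattice induced from $\mathbb F_q[[t]]^d$. Let $\ell(g)$ be the logarithm of the operator norm of $g$ on $V$.

The function $\ell$ is subadditive, bounded on compact sets, zero on $K_r$, and invariant under multiplication by $U$. It is nonnegative because $\det g=1$.

The eigenvalues of $a=\mu(\varpi)$ are $\varpi^{\langle\alpha_i,\mu\rangle}$. Since the $\alpha_i$ span and sum to zero, $\ell(a)\ge\varepsilon\|\mu\|$ for a fixed $\varepsilon>0$. Since $\bar\sigma$ is pointed, word length in $\Lambda_\sigma$ is $O(\|\mu\|)$. Therefore $|a|=O(\ell(a))$ on each $\Lambda_\sigma$.

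**Step 5: condition (ii).** Fix $r$. Choose $r'$ such that $xK_{r'}x^{-1}$ and $x^{-1}K_{r'}x$ lie in $K_r$ for all $x\in C$. Put $e=e_{r'}$ and $J=J_{r'}$. By Step 1, $J^\perp\subset DN$ for a compact set $D$.

Suppose $e_r\pi(g)e_r\ne0$. By (6.1), write $g=xuay$ with $x,y\in C$, $u\in U$ and $a\in\Lambda_\sigma$. Then $e\pi(ua)e\ne0$. For $j\in J\cap aJa^{-1}$,
$$e\pi(ua)e=e\pi(uja)e=\omega(u,j)\,e\pi(jua)e=\omega(u,j)\,e\pi(ua)e.$$
So $u$ is $\omega$-orthogonal to $J\cap aJa^{-1}$. This group contains $aJ^+a^{-1}$, $J^0$ and $J^-$.

Conjugation by $\mu(\varpi)$ with $\mu\in\sigma$ contracts $U^+$ and fixes $U^0$, and its inverse contracts $U^-$. By invariance and continuity of $\omega$,
$$\omega(U^+,U^+U^0)=\omega(U^-,U^-U^0)=1.$$
Write $u=u^+u^0u^-$. The orthogonality relations for $u$ become
$$\omega(u^+,J^-)=\omega(u^0,J^0)=\omega(a^{-1}u^-a,J^+)=1.$$
Since $J=J^+J^0J^-$, the elements $u^+$, $u^0$ and $a^{-1}u^-a$ all lie in $J^\perp$. Hence
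$$g=x\,(u^+u^0)\,a\,(a^{-1}u^-a)\,y\ \in\ CDN\,a\,DNC.$$

The group $N$ acts by scalars, and $\ell(a)=\ell(x^{-1}gy^{-1})\le\ell(g)+O(1)$. By Step 4, condition (ii) holds with $C_r=CD\cup DC$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem A.** Let $\mathbf G$ be affine and let $\pi$ be a factor representation of $\mathbf G(k)$. By Proposition 4.2 and induction in stages, $\pi$ is induced from a reduced pair $(H,\pi')$, and the commutants of $\pi$ and $\pi'$ are isomorphic. By Proposition 6.1, $\pi'$ is of type I, and so $\pi$ is too. If $\pi$ is irreducible, then $\pi'$ is irreducible and admissible. The λ-group $H$ has the form stated in the theorem.

A general $\mathbf G$ has an affine normal subgroup scheme $\mathbf N$ with $\mathbf G/\mathbf N$ proper [Bri, Theorem 2]. Apply Lemma 1.1 to the graph of the quotient map on finitely many affine charts. It shows that the image of $\mathbf G(k)$ in the compact group $(\mathbf G/\mathbf N)(k)$ contains a dense open subset of its closure. Being a subgroup, this image is closed.

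By the open mapping theorem, $\mathbf G(k)/\mathbf N(k)$ is compact. A group with a closed cocompact normal subgroup of type I is of type I [BE, §2.2]. ∎

**Proof of Theorem B.** For unitary representations it suffices, by Propositions 4.2 and 6.1, to check that admissibility passes from $\pi'$ to $\pi=\operatorname{Ind}_{G_\chi}^G\pi'$ in a Mackey step along $A$, when $G$ is unipotent.

Let $K\subset G$ be a compact open subgroup, and let $f$ be a left $K$-invariant function in the induced space. If $f(g)\ne0$, then $g\chi$ is trivial on $K\cap A$, so it lies in a fixed compact subset of $X(A)$. By Proposition 3.1, $G/G_\chi\to X(A)$ is a closed embedding. Hence $f$ is supported on a fixed finite set of double cosets $KgG_\chi$.

On each of them $f$ is determined by $f(g)$, which lies in the finite-dimensional space of vectors fixed by $g^{-1}Kg\cap G_\chi$. So $\pi$ is admissible, and $\mathbf G(k)$ is CCR.

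Now let $V$ be an irreducible smooth representation of $G=\mathbf G(k)$. The group $G$ is an increasing union of compact open subgroups. So $C_c^\infty(G)$ is an increasing union of finite-dimensional $C^*$-algebras. The same holds for its quotient $\mathcal B$ by the annihilator of $V$, and $\mathcal B$ is prime.

Every nonzero closed ideal of the AF completion of $\mathcal B$ meets $\mathcal B$ nontrivially [Bra, Lemma 3.1]. The completion is therefore prime and separable, hence primitive [Di]. A faithful irreducible representation of it gives an irreducible unitary representation $\pi$ of $G$, which is admissible by the first part.

For small $K$, both $V^K$ and $\pi^K$ are simple modules over the matrix algebra $e_K\mathcal Be_K=\operatorname{End}(\pi^K)$, so they are isomorphic. The smooth part $\pi^\infty$ is irreducible because $\pi$ is admissible. An irreducible smooth representation is determined by its Hecke module of $K$-fixed vectors when that module is nonzero. Hence $V\cong\pi^\infty$, which is admissible and unitarizable. ∎
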